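# The genus expansion of convex matrix models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full $1/N^2$ expansion for every multi-matrix model with a uniformly convex polynomial potential, with no smallness assumption on the couplings. The coefficients are analytic continuations of the generating functions of maps, on a complex domain independent of the genus. The remainder after $g$ terms is at most $C^{g+1}(2g)!\,N^{-2g}$, so optimal truncation is accurate to $e^{-N/C}$. The estimates hold for lattice matrix fields uniformly in the volume, and for the ground state energy of multi-matrix quantum mechanics. We also prove strong convergence for all these potentials.

## 1. Introduction

### 1.1 The problem and previous results

Let $W$ be a self-adjoint polynomial in $m$ noncommuting variables, and put $V=\frac12\sum_iX_i^2+W$. The associated matrix model is the probability measure proportional to $e^{-N\operatorname{Tr}V(X)}dX$ on $m$-tuples of Hermitian $N\times N$ matrices. By 't Hooft [tH] and Brézin–Itzykson–Parisi–Zuber [BIPZ], its free energy is formally a series in $N^{-2}$ whose $g$-th coefficient counts maps of genus $g$. The problem is to decide when, and how accurately, this series describes the integral.

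For $0<c\le1$, call $V$ **$c$-convex** if $\operatorname{Tr}V(X)-\frac c2\sum_i\operatorname{Tr}X_i^2$ is convex for every $N$. This is the hypothesis of [MS]. Examples are $W=\lambda(\sum_iX_i^2)^2$ for any $\lambda\ge0$, and sums of convex polynomials of real linear combinations of the $X_i$.

For one matrix the expansion is known throughout the off-critical one-cut regime [APS, EM, BG]. The coefficients of topological recursion grow at most like $C^g(2g)!$ [BEG]. General multi-matrix models have no eigenvalue representation, and the best results are the following.

* **Small coupling.** After the first two orders were obtained in [GM1, GM2], Maurel-Segala [MS] proved the expansion to order $g$ for $c$-convex potentials with couplings below a threshold depending on $g$. Parraud and Schnelli [PS] made the threshold independent of $g$. They also treat small nonconvex perturbations with a cutoff.
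* **Leading order.** Guionnet and Shlyakhtenko [GS] proved convergence, analyticity of the planar limit, and convergence of operator norms. They assume a stronger form of convexity, given by an operator inequality. Jekel [Je] proved convergence for uniformly convex, semiconcave potentials.
* **Nearly quadratic smooth potentials.** Jekel, Nikitopoulos and Parraud [JNP] obtained the expansion to order $g$ for noncommutative smooth $W$ whose second derivative obeys a bound of order $1/g$. They also proved strong convergence under a bound on the second derivative. They note that a condition independent of $g$ seems out of reach of their method.

We remove the smallness assumption for all uniformly convex polynomials.

### 1.2 Results

The same proof applies to matrix-valued fields. A **geometry** consists of a finite abelian group $\Lambda$, the generator $\Delta$ of a symmetric translation-invariant random walk on $\Lambda$, and a number $h>0$, such that
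$$h^{-1}(1-\Delta)^{-1}(0,0)\le2. \tag{1.1}$$
Put an $m$-tuple $X_u$ of Hermitian matrices at each site $u\in\Lambda$, with joint law
$$\frac1{Z_N(W)}\exp\Big(-Nh\sum_{u\in\Lambda}\operatorname{Tr}\Big[V(X_u)-\frac12\sum_iX_{u,i}(\Delta X)_{u,i}\Big]\Big)\,dX. \tag{1.2}$$
The ordinary matrix model is $\Lambda=\{0\}$, $h=1$. Every discrete torus with its Laplacian and $h=1$ is also a geometry.

Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and
$$F_N(W)=\frac1{N^2h|\Lambda|}\log\frac{Z_N(W)}{Z_N(0)}.$$
An **observable** $O$ is a product of normalized traces of words in the $X_{u,i}$. Its degree is its total number of letters.

Fix a compact convex set $\mathcal W\ni0$ of self-adjoint polynomials of degree at most $k+1$, where $k\geq 1$, such that $V$ is $c$-convex for every $W\in\mathcal W$. Let $\mathcal E$ be its complex linear span, with any norm. Every $c$-convex potential is covered, by taking $\mathcal W=[0,1]W$.

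**Theorem A.** There is a convex open neighbourhood $\mathcal U$ of $\mathcal W$ in $\mathcal E$ with the following property. For every geometry and every observable $O$, there are holomorphic functions $O^{(g)}$ on $\mathcal U$ such that, for all $g\ge0$, $N\ge1$ and $W\in\mathcal W$,
$$\sup_{\mathcal U}|O^{(g)}|\le C^{g+1}(2g)!,\qquad
\Big|\mathbb E_W O-\sum_{j<g}\frac{O^{(j)}(W)}{N^{2j}}\Big|\le\frac{C^{g+1}(2g)!}{N^{2g}}. \tag{1.3}$$
The constant $C$ depends only on $\mathcal W$, $c$ and $\deg O$. The same holds for $F_N$, and for $N^{2r-2}$ times the joint cumulant of $r$ normalized traces.

The Taylor series of the coefficients at $W=0$ are those given by the formal Wick expansion. In particular, for the ordinary matrix model with $W=\sum_jt_jw_j$ and monomials $w_j$, the free energy coefficient $F^{(g)}$ is the analytic continuation of
$$\sum_{\mathbf n\ne0}\ \prod_j\frac{(-t_j)^{n_j}}{n_j!}\ \mathcal C_g^{\mathbf n},$$
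where $\mathcal C_g^{\mathbf n}$ counts connected maps of genus $g$ with $n_j$ labelled stars of type $w_j$, as in [MS].

Taking $g=\lfloor N/(2e\sqrt C)\rfloor$ in (1.3) gives an error $O(e^{-N/C'})$. Growth of order $(2g)!$ and corrections exponentially small in $N$ are what is predicted in physics [Sh]. The factorial in the first bound of (1.3) is optimal (Remark 6.1).

**Corollary B.** Let $E_N(W)$ be the lowest eigenvalue of the Hamiltonian
$$-\tfrac1{2N}\nabla^2+N\operatorname{Tr}V(X)$$
on $m$-tuples of Hermitian matrices, where $\nabla^2$ is the Laplacian for the inner product $\sum_i\operatorname{Tr}X_iY_i$. Then $N^{-2}E_N(W)$ has an expansion satisfying (1.3), with coefficients holomorphic on $\mathcal U$. So does any infinite-volume limit of the quantities in Theorem A.

**Theorem C.** Fix a geometry and a $c$-convex polynomial $V$. There are self-adjoint elements $x_{u,i}$ in the $C^*$-algebra of a free semicircular family, with trace $\tau$, such that almost surely, for every noncommutative polynomial $P$,
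$$\operatorname{tr}P(X)\to\tau(P(x)),\qquad \|P(X)\|_{\rm op}\to\|P(x)\|_{\rm op}.$$

We do not treat nonconvex potentials. For those, an expansion of this form can fail already for one matrix.

### 1.3 Method

Convexity gives stability in the Hilbert–Schmidt norm. Earlier proofs of the expansion need stability in much stronger norms, and obtain it from smallness. We instead write the matrices as functions of the white noise driving their Langevin dynamics, and measure these functions by the Hilbert norms of their Wiener chaos kernels. Contractions between different kernels are bounded by Cauchy–Schwarz, and Wick ordering eliminates all other contractions.

There are two main steps. First, the $N=\infty$ solution has exponentially decaying kernels (Section 4). Second, in suitable norms, multiplication at finite $N$ is a small perturbation of free multiplication up to degree proportional to $N$ (Section 3). A contraction argument then gives exponentially accurate approximations that are holomorphic in $N^{-2}$.

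Constructing the large-$N$ limit from Langevin dynamics goes back to [GH] in physics and is the method of [GS]. Wick-ordered trace polynomials and their product formula are studied in [AB], and the free product formula is in [BS]. We also use the Maurey–Pisier rotation [Pi], the Combes–Thomas conjugation [CT], and the parameter trick for proving analyticity [An].

**Conventions.** For a tuple of matrices, $|A|^2=\sum_i\operatorname{tr}A_i^*A_i$. For a random tuple, $\|A\|_p^p=\sum_i\mathbb E\operatorname{tr}(A_i^*A_i)^{p/2}$. The cyclic gradient is given on words by $D_iw=\sum_{w=w'X_iw''}w''w'$. We write $T(X)$ for the derivative of $X\mapsto DW(X)$. Thus $c$-convexity means that $1+T(X)\ge c$ at every Hermitian tuple. Constants $C$ may change from line to line. They never depend on $N$, on the geometry, or on the choice of $W\in\mathcal W$.

## 2. The stationary Langevin solution

Let $B_{u,i}$ be independent two-sided Hermitian Brownian motions with $\mathbb E\operatorname{tr}B_{u,i}(1)^2=1$. Let $H=L^2(\mathbb R\times\Lambda\times\{1,\dots,m\})$, with bilinear pairing $(\xi,\xi')=\int\xi\xi'$. The matrices $G(\xi)=\sum_{u,i}\int\xi(s,u,i)\,dB_{u,i}(s)$ satisfy
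$$\mathbb E\,G(\xi)_{ab}G(\xi')_{a'b'}=N^{-1}(\xi,\xi')\,\delta_{ab'}\delta_{ba'}. \tag{2.1}$$
The measure (1.2) is invariant for
$$dX_u=\big((\Delta X)_u-DV(X_u)\big)dt+\sqrt{2/h}\,dB_u. \tag{2.2}$$

Let $p_t$ be the kernel of $e^{t\Delta}$. Suppose that $M_u(t)\ge c$ are symmetric operators on Hermitian tuples, continuous in $t$. The propagator $J$ of $\dot y_u=(\Delta y)_u-M_u(t)y_u$ satisfies
$$\|J_{uv}(t,s)\|\le e^{-c(t-s)}p_{t-s}(u-v). \tag{2.3}$$
This follows from the Lie–Trotter formula, since $p_t\ge0$.

Start (2.2) from $0$ at a time $t_0<0$, and let $Z$ be the corresponding solution for $W=0$. By (1.1), $Z_u(t)$ is a GUE tuple of variance at most $2$. The difference $Y=X-Z$ solves
$$\dot Y=\Delta Y-\big(DV(Z+Y)-DV(Z)\big)-DW(Z).$$
By (2.3), the solution is global and all moments of $|X_u(t)|$ are bounded uniformly. Also by (2.3), two solutions with the same noise approach each other exponentially fast. Letting $t_0\to-\infty$ therefore gives a stationary solution, whose law at each time is (1.2).

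The translations $U_{t,u}$ of $\mathbb R\times\Lambda$ act unitarily on $H$, on its tensor powers, and on square-integrable functions of the noise. On each of these spaces define
$$e^{-t\mathcal A}=\sum_up_t(u)U_{-t,u},\qquad \mathcal K=\int_0^\infty e^{-t}e^{-t\mathcal A}\,dt=(1+\mathcal A)^{-1}.$$
The first formula is a strongly continuous contraction semigroup. Hence $\operatorname{Re}\langle\mathcal Ay,y\rangle\ge0$ and $\|\mathcal K\|\le1$.

From now on $X$ denotes the stationary solution at time $0$ and site $0$, so that $X_u(t)=U_{t,u}X$. For $W=0$ it equals $Z=G(\zeta)$, for a tuple $\zeta$ of real vectors with $\|\zeta_i\|^2\le2$. Duhamel's formula reads
$$X+\mathcal K\,DW(X)=Z. \tag{2.4}$$

**Lemma 2.1 (stability).** Let $X'$ be a Hermitian tuple that is a function of the noise and has all moments. If $X'+\mathcal KDW(X')=Z+\mathcal KR$ with $R\in L^2$, then $\|X'-X\|_2\le\|R\|_2/c$.

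*Proof.* The difference $X'-X$ lies in the range of $\mathcal K$, and $\mathcal A(X'-X)+DV(X')-DV(X)=R$. Take the real inner product with $X'-X$ and use convexity. ∎

Let $\Pi_n$ be the projection onto the $n$-th Wiener chaos, applied entrywise.

**Lemma 2.2.** We have $\|X\|_p\le C_p$ for all $p<\infty$, and
$$\sum_n(1+n)^4\|\Pi_nX\|_2^2\le C.$$

*Proof.* It suffices to treat the solution started at $t_0$, uniformly in $t_0,t,u$. Let $B'$ be an independent copy of $B$. Let $X^\theta,Z^\theta$ be driven by $B\cos\theta+B'\sin\theta$. They are smooth in $\theta$, because $X^\theta-Z^\theta$ solves a polynomial ODE. Write $X^{(j)},Z^{(j)}$ for their $\theta$-derivatives. The joint law of these derivatives does not depend on $\theta$, so we estimate them at $\theta=0$.

Differentiating the ODE and using (2.3) gives, for $j\ge1$,
$$|X_u^{(j)}(t)-Z_u^{(j)}(t)|\le\int_{t_0}^te^{-c(t-s)}\sum_vp_{t-s}(u-v)\,|R_{j,v}(s)|\,ds. \tag{2.5}$$
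Here $R_j$ is $T(X)Z^{(j)}$ plus a linear combination of words in $X,X^{(1)},\dots,X^{(j-1)}$ whose derivative orders add up to $j$. Since $\|A\|_{\rm op}\le\sqrt N|A|$, induction shows that every moment of $\|X^{(j)}\|_{\rm op}$ is bounded by a polynomial in $N$.

*The first derivative.* We have $X^{(1)}(t)=\sqrt{2/h}\int_{t_0}^tJ(t,s)\,dB'(s)$, where $J$ depends only on $B$. Conditionally on $B$, the tuple $X^{(1)}_u(t)$ is centred Gaussian. Its covariance is at most that of a standard GUE tuple $\mathsf G$ multiplied by
$$\frac2h\int_0^\infty e^{-2cs}\sum_vp_s(v)^2\,ds=h^{-1}(c-\Delta)^{-1}(0,0)\le\frac2c.$$
So $\mathbb E\Phi(X^{(1)})\le\mathbb E\Phi(C\mathsf G)$ for every convex function $\Phi$.

Now $X^{\pi/2}$ is an independent copy of $X^0$, and their difference is the integral of $X^{(1)}$ over $[0,\pi/2]$. Jensen's inequality gives the same convex domination for $X-\mathbb EX$. By unitary invariance, the components of $\mathbb EX$ are scalar matrices, and they are bounded because $\|X\|_2\le C$. This proves $\|X\|_p\le C_p$.

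Take $\Phi=\exp(N\|\cdot\|_{\rm op})$ and use the standard bound $\mathbb Ee^{CN\|\mathsf G\|_{\rm op}}\le e^{C'N}$. At any given $(u,t)$, the matrices $X$, $X^{(1)}$ and $Z^{(j)}$ then have operator norm at most $C$ outside an event of probability $Ce^{-N}$. By the polynomial moment bounds and Cauchy–Schwarz, this event contributes $O(1)$ to each estimate below.

*Higher derivatives.* Put $s_j=\sup_{u,t}\|X^{(j)}_u(t)\|_2$. By (2.5) and Hölder's inequality,
$$s_2\le C,\qquad s_3\le C(1+s_2),\qquad s_4\le C\Big(1+s_2+s_3+\sup_{u,t}\|X^{(2)}_u(t)\|_4^2\Big).$$
For each component, expand the identity $\partial_\theta\,\mathbb E\operatorname{tr}\big[X^{(1)}(X^{(2)})^3\big]=0$. It gives
$$\|X^{(2)}\|_4^4\le Cs_3\|X^{(2)}\|_4^2+C.$$
Hence $s_4\le C$.

Finally, Mehler's formula gives $\mathbb E\langle X^\theta,X^0\rangle=\sum_n\|\Pi_nX\|_2^2\cos^n\theta$. Here $\cos^n\theta$ is the characteristic function of a sum $S_n$ of $n$ independent signs. The eighth moment of the spectral measure of the stationary process $\theta\mapsto X^\theta$ is therefore
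$$\|X^{(4)}\|_2^2=\sum_n\mathbb E[S_n^8]\,\|\Pi_nX\|_2^2\ge\sum_nn^4\|\Pi_nX\|_2^2.\qquad∎$$

## 3. Wick products up to degree proportional to $N$

### 3.1 The algebra

A **shape** $\sigma$ consists of an open word with $\ell_0\ge0$ legs and a finite multiset $\lambda$ of nonempty oriented cycles of legs. Its degree $|\sigma|$ is the total number of legs. Let
$$H_\sigma=H^{\otimes\ell_0}\otimes H_\lambda,$$
where $H_\lambda\subset H^{\otimes|\lambda|}$ consists of the tensors invariant under rotations of cycles and permutations of cycles of equal length.

Let $\mathcal D=\bigoplus_\sigma H_\sigma$ be the algebraic direct sum. Write $\mathcal N$ for the degree operator, $P_q$ for the projection onto degrees at most $q$, and $Y_0\in\mathbb C$ for the degree-zero component of $Y$.

Define an evaluation map $I_N$ as follows. For an elementary tensor, put $G(\xi)$ on the leg carrying $\xi$. Multiply along the open word, multiply by the normalized trace along each cycle, and Wick order the whole expression entrywise. Extend by linearity and continuity. For $f\in H_\sigma$, the entries of $I_Nf$ lie in the chaos of order $|\sigma|$. The map $I_N$ commutes with translations and with $\mathcal K$.

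We now define a product depending on $z\in\mathbb C$. Given shapes $\sigma,\sigma'$, concatenate their open words, with that of $\sigma$ on the left. Regard the result as a cycle closed by a **root** mark, which is not a leg. Let $\pi$ be a partial matching between the legs of $\sigma$ and those of $\sigma'$, with $|\pi|$ pairs. Contract its pairs $(\alpha,\beta)$ successively by the rules
$$\text{split: }(\alpha A\beta B)\to(A)(B),\qquad\text{merge: }(\alpha A)(\beta B)\to(AB),$$
and erase empty unrooted cycles. Let $\sigma_\pi$ be the resulting shape and $\gamma(\pi)$ the number of merges. Neither depends on the order of contraction: the final cycles, including empty ones, are the boundary components of the associated ribbon graph.

For $f\in H_\sigma$ and $f'\in H_{\sigma'}$, let $f\frown_\pi f'\in H_{\sigma_\pi}$ be the tensor contraction along $\pi$, followed by symmetrization. Cauchy–Schwarz gives
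$$\|f\frown_\pi f'\|\le\|f\|\,\|f'\|. \tag{3.1}$$
Set
$$f*_zf'=\sum_\pi z^{\gamma(\pi)}f\frown_\pi f'.$$
This product is associative, since either bracketing of three factors sums over all matchings with no pair inside one factor. Reversing all words and conjugating the kernels defines an involution with $(Y*_zY')^*=Y'^**_{\bar z}Y^*$.

By (2.1), a split carries the factor $1$ and a merge carries the factor $N^{-2}$. The product formula for Wick polynomials [Ja, Chapter 3] therefore gives
$$I_N(Y)I_N(Y')=I_N(Y*_{N^{-2}}Y'),\qquad I_N(Y^*)=I_N(Y)^*,\qquad \mathbb E\operatorname{tr}I_NY=Y_0.$$
Closing the open word into a cycle and symmetrizing defines a map $\operatorname{tr}$ on $\mathcal D$, with $I_N\operatorname{tr}Y=\operatorname{tr}I_NY$.

Call $\pi$ **basic** if, for some $j\ge0$, it consists of the nested pairing of the last $j$ legs of the left open word with the first $j$ legs of the right open word. Write $\frown_j$ for this contraction. Let $Y\cdot Y'$ be the product obtained by keeping only basic matchings. On elements without cycles, this is the product of Wick polynomials in free semicircular variables [BS].

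### 3.2 A counting lemma

Fix $0<\kappa\le1$ and put $b=\kappa/12$. For $M\ge2$ and $0<\eta\le\frac12$, define
$$d(\ell)=\frac1M+\frac{\eta}{(1+b\ell)^3}\quad(\ell\ge1),\qquad d(\sigma)=\prod_{\text{cycles of }\sigma}d(\text{length}).$$
The open word has weight $1$. Note that $d\le1$.

**Lemma 3.1.** There are $C,\eta_0>0$ depending only on $\kappa$, and for each $\eta\le\eta_0$ a constant $K=K(\kappa,\eta)$, with the following property. For all $M\ge2$ and all shapes $\sigma,\sigma'$ of degrees $n,n'$,
$$\sum_{\pi\text{ not basic}}e^{-\kappa|\pi|}M^{-2\gamma(\pi)}d(\sigma_\pi)\le C\big(\eta+e^{Knn'/M}-1\big)\,d(\sigma)d(\sigma').$$

*Proof.* Order the legs of $\sigma$ as follows. First read its open word from right to left. Then read each of its cycles in turn, from right to left, starting anywhere. Contract the pairs of $\pi$ in this order.

The *cost* of a step is the factor by which it multiplies the weight $d$ of the current shape, times $M^{-2}$ if the step is a merge. The product of all costs is $M^{-2\gamma(\pi)}d(\sigma_\pi)/(d(\sigma)d(\sigma'))$. Fix the earlier steps, and consider the next pair $(\alpha,\beta)$, with $\alpha$ a leg of $\sigma$.

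*Merges.* Every merge costs at most $8/(\eta M)$. Indeed:

* If one cycle is rooted and the other has length $\ell$, the cost is $M^{-2}/d(\ell)\le1/M$.
* If the cycles are unrooted, with lengths $\ell$ and $\ell'\ge2$, then $d(\ell+\ell'-2)\le d(\ell)$. The cost is again at most $1/M$.
* If both have length $1$, the cost is $M^{-2}d(1)^{-2}\le8/(\eta M)$.

The first step that uses a given cycle of $\sigma$ is a merge, because that cycle is still intact.

*Splits.* In a split, $\alpha$ therefore lies in the component of $\sigma$ used by the preceding step, or in the open word if there is no preceding step. Write the current cycle as $(\alpha A\beta B)$. Let $\ell^-$ and $\ell^+$ be the numbers of legs in $A$ and $B$. In the component of $\sigma$ containing $\alpha$, let $a^-$ be the number of legs skipped since the preceding step (or since the start). Let $a^+$ be the number of legs of this component that come after $\alpha$ in our order.

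A contraction changes adjacency only at the contracted legs. So the $a^-$ skipped legs are still immediately to the right of $\alpha$, and the $a^+$ later legs are immediately to its left. Consequently:

* $a^-\le\ell^-$ and $a^+\le\ell^+$;
* each of the pairs $(a^-,\ell^-)$ and $(a^+,\ell^+)$ determines $(\alpha,\beta)$;
* if $\alpha$ belongs to the open word of $\sigma$, then the root lies in $B$.

We distinguish three kinds of split.

1. *Closing:* $\alpha$ belongs to a cycle of $\sigma$, and $\ell^+=0$. There is at most one such pair, and it uses the last leg of that cycle. Its cost is at most $27/\eta$, since $d(\ell)/d(\ell+2)\le27$ and $1/d(2)\le27/\eta$.

2. *Adjacent:* the split is not closing, and $\ell^-=0$. There is at most one such pair. Its cost is at most $(1+2b)^3\le e^{\kappa/2}$.

3. Every other split costs at most
$$\frac{128}M+64\eta\Big[(1+b\ell^-)^{-3}+(1+b\ell^+)^{-3}\Big]. \tag{3.2}$$
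For a rooted cycle, this holds because the cost is the weight of the nonempty unrooted piece. For an unrooted cycle, both $\ell^\pm\ge1$, and $d(\max\ell^\pm)\le64\,d(\ell^-+\ell^++2)$.

Expand the product of these bounds, treating the two terms of (3.2) as two different types of step. Call a step *generic* if it is a merge or uses the term $128/M$. Call it *near* if it uses the other term. A generic step has weight at most $128/(\eta M)$. The total weight of all possible next near steps is at most
$$128\,\eta\sum_{\ell\ge0}(\ell+1)(1+b\ell)^{-3}=C_1\eta.$$

Choose $\eta_0\le\frac12$ so that $e^{\kappa/2}+C_1\eta_0\le e^{3\kappa/4}$. Include now the factor $e^{-\kappa}$ for each step. From any state, the total weight of all runs of adjacent and near steps, including the empty run, is at most $L=(1-e^{-\kappa/4})^{-1}$.

Fix the set $S$ of legs of $\sigma$ at which generic steps occur. The sequence of steps begins with a run in the open word. Each generic step has at most $n'$ possible partners. Before the next generic step, it is followed by a run and then by at most one closing step. The total weight for this $S$ is therefore at most
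$$L\,(Kn'/M)^{|S|},\qquad K=\frac{128}\eta\,L\Big(1+\frac{27}\eta\Big).$$
The sum over nonempty $S$ is at most $L(e^{Knn'/M}-1)$.

If $S$ is empty and all steps are adjacent, then $\pi$ is basic. If $S$ is empty and some step is near, cut the run at its first near step. These terms contribute at most $L^2C_1\eta$. ∎

### 3.3 The norms

With $K$ as in Lemma 3.1, put $\varepsilon=\kappa\eta/(2K)$. For $j\in\{2,3\}$, define norms on elements of degree at most $\varepsilon M$ by
$$\|Y\|_{[j]}=\sum_\sigma\omega_j(|\sigma|)\,d(\sigma)\,\|Y_\sigma\|,\qquad\omega_j(n)=\exp\Big(j\kappa n-\frac{Kn^2}{\eta M}\Big).$$
On $[0,\varepsilon M]$, the slope of $\log\omega_j$ lies between $(j-1)\kappa$ and $j\kappa$. The maps $\mathcal K$, $P_q$, $\operatorname{tr}$ and $Y\mapsto Y_0$ are contractions. Moreover,
$$\|(1-P_q)Y\|_{[2]}\le e^{-\kappa q}\|Y\|_{[3]}. \tag{3.3}$$

**Proposition 3.2.** The following bounds hold with $C$ depending only on $\kappa$.

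(a) If $\deg Y+\deg Y'\le\varepsilon M$ and $|z|\le M^{-2}$, then
$$\|Y\cdot Y'\|_{[j]}\le C\|Y\|_{[j]}\|Y'\|_{[j]},\qquad\|Y*_zY'-Y\cdot Y'\|_{[j]}\le C\eta\,\|Y\|_{[j]}\|Y'\|_{[j]}.$$

(b) If $N\ge M$ and $\deg Y\le\varepsilon M$, then $\|I_NY\|_2\le C\|Y\|_{[2]}$.

*Proof.* It suffices to consider single shapes. Put $t=Knn'/M$. Then
$$\omega_j(n+n'-2|\pi|)\le e^{-\kappa|\pi|}\omega_j(n+n')=e^{-\kappa|\pi|}e^{-2t/\eta}\omega_j(n)\omega_j(n').$$
By (3.1), the basic matchings contribute a geometric series. For the other matchings, apply Lemma 3.1 and the inequality $(e^t-1)e^{-2t/\eta}\le te^{-t/\eta}\le\eta$. This proves (a).

For (b), let $f\in H_\sigma$ have degree $n$. Only complete matchings contribute to $(f^**_{N^{-2}}f)_0$. A complete matching can be basic only if $\sigma$ has no cycles, and then $d(\sigma)=1$. Lemma 3.1 thus gives
$$\|I_Nf\|_2^2\le Ce^{\kappa n+Kn^2/M}d(\sigma)^2\|f\|^2\le Ce^{2\kappa n}d(\sigma)^2\|f\|^2.$$
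Since $\omega_2(n)\ge e^{\kappa n}$, this proves (b). ∎

In particular, for fixed $f_1,\dots,f_r\in\mathcal D$ without cycles,
$$\lim_{N\to\infty}\mathbb E\operatorname{tr}(I_Nf_1\cdots I_Nf_r)=(f_1\cdot\ldots\cdot f_r)_0. \tag{3.4}$$
To see this, take $M=N$ in (a), let $N\to\infty$, and then let $\eta\to0$.

## 4. Exponential decay of the large-$N$ solution

Let $\mathcal F=\bigoplus_nH^{\otimes n}$ be the full Fock space. It is the Hilbert completion of the elements of $\mathcal D$ without cycles, for the inner product $(f^*\cdot f')_0$. In this section, polynomials are evaluated with the basic product.

For $0\le\delta\le1$, put
$$\|f\|_{(\delta)}=\|(1+\delta\mathcal N)^{7/4}f\|,\qquad\mathcal S=\{f:\|f\|_{(1)}<\infty\}.$$
The next lemma is a variant of the Haagerup–Bożejko inequality.

**Lemma 4.1.** Suppose $|\theta_j|\le(1+j)^{1/8}$. Then, uniformly in $\delta$,
$$\Big\|\sum_{n,n'}\sum_{j\le\min(n,n')}\theta_j\,f_n\frown_jf'_{n'}\Big\|_{(\delta)}\le C\|f\|_{(1)}\|f'\|_{(\delta)}.$$
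The same holds with the two norms on the right exchanged.

*Proof.* Write $w(n)=(1+\delta n)^{7/4}$, so that $w(n+n')\le4w(\max(n,n'))$.

For the terms with $n\le n'$, fix $n$ and $j$. Different values of $n'$ give orthogonal vectors. These terms therefore contribute at most
$$4\|f'\|_{(\delta)}\sum_n(1+n)^{9/8}\|f_n\|.$$
For $n>n'$, fix $n'$ and $j$ instead, and use $w(n)/w(n')\le((1+n)/(1+n'))^{7/4}$. These terms contribute at most
$$4\|f\|_{(1)}\sum_{n'}(1+n')^{-5/8}w(n')\|f'_{n'}\|.$$
Both sums are bounded as required by Cauchy–Schwarz, since $\sum(1+n)^{-5/4}<\infty$. The other estimate is symmetric. ∎

Thus multiplication is continuous on $\mathcal S$, and $\mathcal S$ acts boundedly on $\mathcal F$ on both sides. For $x\in\mathcal S^m$, the derivative $T(x)$ of $DW$ is a matrix of polynomials in the left and right multiplications by the $x_i$. If $x$ is self-adjoint and $W\in\mathcal W$, then
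$$\operatorname{Re}\langle(1+T(x))y,y\rangle\ge c\|y\|^2\qquad(y\in\mathcal F^m). \tag{4.1}$$
For self-adjoint $x,y$ of finite degree, this follows by applying the matrix inequality to $I_Nx$ and $I_Ny$ and using (3.4). It extends by continuity. It extends to general $y$ by splitting into real and imaginary parts, since $T(x)$ preserves self-adjointness.

We will use the following fact twice. Suppose $T$ is bounded and $\operatorname{Re}(1+T)\ge c/2$. By the bounded perturbation theorem, $-(\mathcal A+1+T)$ generates a semigroup of norm at most $e^{-ct/2}$. Hence
$$(1+\mathcal KT)^{-1}=1-(\mathcal A+1+T)^{-1}T,\qquad\|(1+\mathcal KT)^{-1}\|\le1+2\|T\|/c. \tag{4.2}$$
Note also that $\mathcal K$ commutes with functions of $\mathcal N$.

**Proposition 4.2.** There are $a,C>0$ such that, for every $W\in\mathcal W$, the equation
$$x+\mathcal K\,DW(x)=\zeta \tag{4.3}$$
has a self-adjoint solution with $\|e^{a\mathcal N}x\|\le C$.

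*Proof.* Suppose first that $W\in\mathcal W$ has a self-adjoint solution $x\in\mathcal S^m$.

*Step 1: an a priori bound.* The tuple $X'=I_NP_qx$ satisfies the equation in Lemma 2.1 with
$$R=DW(X')-I_NP_qDW(x).$$
By (3.4), $\|R\|_2\to\|DW(P_qx)-P_qDW(x)\|$ as $N\to\infty$. By Lemma 4.1, this limit tends to $0$ as $q\to\infty$. Also $\|\Pi_nX'\|_2\to\|x_n\|$ for $n\le q$. Apply Lemmas 2.1 and 2.2 to any fixed finite set of degrees, and let first $N$ and then $q$ tend to infinity. We obtain
$$\sum_n(1+n)^4\|x_n\|^2\le C. \tag{4.4}$$

*Step 2: inverting the linearization on $\mathcal S^m$.* Let $\mathsf M$ be left or right multiplication by a component of $x$, and let $w=(1+\delta\mathcal N)^{7/4}$. Multiplication by a kernel $f_n$ is a sum of $n+1$ operators. Each has norm at most $\|f_n\|$ and shifts the degree by a fixed amount of modulus at most $n$.

Apply this to $P_sx$. To the remainder apply Lemma 4.1, noting that $\|x-P_sx\|_{(1)}\le Cs^{-1/4}$ by (4.4). This gives, in operator norm on $\mathcal F$,
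$$\|w\mathsf Mw^{-1}-\mathsf M\|\le C(s+1)^2\big((1+\delta s)^{7/4}-1\big)+Cs^{-1/4}.$$
Choose $s$ large and then $\delta>0$ small, so that $\|wT(x)w^{-1}-T(x)\|\le c/2$. These choices are uniform in $W$ and in the geometry. By (4.1) and (4.2), the operator $L=1+\mathcal KT(x)$ is invertible on $\mathcal S^m$, with $\|L^{-1}\|\le C$.

*Step 3: deforming the potential and the product.* For $0<a\le1$, define
$$f\cdot_af'=\sum_{n,n',j}e^{-2aj}f_n\frown_jf'_{n'}.$$
Then $e^{-a\mathcal N}(f\cdot_af')=(e^{-a\mathcal N}f)\cdot(e^{-a\mathcal N}f')$. Since $1-e^{-2aj}\le(2aj)^{1/8}$, Lemma 4.1 shows that $\cdot_a$ differs from the basic product by $O(a^{1/8})$ as a bilinear map on $\mathcal S$.

For $W'\in\mathcal W$, set
$$\Psi(y)=y+\mathcal K\,DW'(y)-e^a\zeta,$$
where $DW'$ is now evaluated with $\cdot_a$. For $\|y-x\|_{(1)}\le r\le1$,
$$\|\Psi(x)\|_{(1)}\le C(a^{1/8}+\|W'-W\|),\qquad\|\Psi'(y)-L\|\le C(r+a^{1/8}+\|W'-W\|).$$
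Choose $r$ small, and then $a$ and $\|W'-W\|$ below uniform positive thresholds. The map $y\mapsto y-L^{-1}\Psi(y)$ is then a contraction of this ball, and it preserves self-adjointness. If $y$ is its fixed point, then $x'=e^{-a\mathcal N}y$ solves (4.3) for $W'$, and $\|e^{a\mathcal N}x'\|\le C$.

For $W=0$, the tuple $x=\zeta$ is a solution. Step 1 restores the same a priori bound after each application of Step 3. So finitely many steps of uniform length along the segment $[0,1]W$ reach any $W\in\mathcal W$. ∎

## 5. Exponentially accurate approximations

Fix $W_0\in\mathcal W$, and let $x$ be given by Proposition 4.2. Put $x^q=P_qx$. Let $T_q$ be the derivative of $DW_0$ at $x^q$ for the basic product. Define
$$L_q=1+\mathcal KP_qT_q\quad\text{on }P_q\mathcal D^m.$$

Conjugation by $e^{\pm4\kappa\mathcal N}$ changes multiplication by a component of $x^q$, as an operator on $\mathcal F$, by at most
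$$\sum_n(n+1)(e^{4\kappa n}-1)\|x_n\|.$$
This tends to $0$ with $\kappa$, uniformly in $q$, $W_0$ and the geometry. We now fix $\kappa\le\min(1,a/8)$ so small that these conjugations change $T_q$ by at most $c/2$. We use the norms of Section 3.3 with this $\kappa$, summing over components for tuples. In this section, constants $C$ do not depend on $q$, $M$ or $\eta$.

**Lemma 5.1.** If $q\le\varepsilon M$, then $L_q$ is invertible, and $\|L_q^{-1}\|\le C$ for both norms $\|\cdot\|_{[j]}$.

*Proof.* Basic multiplication by $x^q$ does not touch the cycles. So $L_q$ preserves each Hilbert space $(P_{q-|\lambda|}\mathcal F)^m\otimes H_\lambda$. On this space, $P_qT_q$ is a compression of the operator $T_q$ on $\mathcal F^m$, tensored with the identity.

By (4.1), (4.2) and the choice of $\kappa$, both operators $e^{\pm4\kappa\mathcal N}L_q^{-1}e^{\mp4\kappa\mathcal N}$ have Hilbert space norm at most $C$ there. The block of $L_q^{-1}$ from degree $n$ to degree $n'$ therefore has norm at most $Ce^{-4\kappa|n-n'|}$. Since $\omega_j(n')/\omega_j(n)\le e^{3\kappa|n-n'|}$, summing over $n'$ proves the lemma. ∎

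Write $DW_z$ for $DW$ evaluated with the product $*_z$.

**Proposition 5.2.** There are $\rho,\eta_1>0$ and $q_0\ge1$, independent of $W_0$ and of the geometry, with the following property. Suppose
$$\eta\le\eta_1,\qquad q\ge q_0,\qquad kq\le\varepsilon M,\qquad|z|\le M^{-2},\qquad W\in\mathcal E,\quad\|W-W_0\|<\rho.$$
Then the equation
$$Y+\mathcal KP_q\,DW_z(Y)=\zeta \tag{5.1}$$
has a solution $Y_q=Y_q(z,W)\in P_q\mathcal D^m$. It is holomorphic in $(z,W)$ in the interior of this range, does not depend on $M$ or $\eta$, and satisfies
$$\|Y_q-x^q\|_{[3]}\le C\big(\eta+\|W-W_0\|+e^{-\kappa q}\big). \tag{5.2}$$
If also $k(q+1)\le\varepsilon M$, then
$$\|Y_{q+1}-Y_q\|_{[2]}\le Ce^{-\kappa q}. \tag{5.3}$$
If $W\in\mathcal W$, $N\ge M$ and $z=N^{-2}$, then $I_NY_q$ is Hermitian, and the solution $X$ of (2.4) satisfies
$$\|X-I_NY_q\|_2\le C\|(1-P_q)DW_z(Y_q)\|_{[2]}\le Ce^{-\kappa q}. \tag{5.4}$$

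*Proof.* On elements without cycles, consider the norm
$$\|f\|_*=\sum_ne^{3\kappa n}\|f_n\|.$$
It dominates both norms $\|\cdot\|_{[j]}$, and the basic product is bounded for it. By Proposition 4.2, $\|x\|_*\le C$ and $\|x-x^q\|_*\le Ce^{-\kappa q}$.

Put $\Psi_q(Y)=Y+\mathcal KP_qDW_z(Y)-\zeta$. By (4.3),
$$\Psi_q(x^q)=\mathcal KP_q\big(DW_z(x^q)-DW_0(x)\big),$$
where $DW_0(x)$ is the gradient of $W_0$ evaluated with the basic product. Let $\|Y-x^q\|_{[j]}\le r\le1$. Proposition 3.2(a) gives, in either norm,
$$\|\Psi_q(x^q)\|_{[j]}\le C(\eta+\|W-W_0\|+e^{-\kappa q}),\qquad\|\Psi_q'(Y)-L_q\|\le C(r+\eta+\|W-W_0\|).$$
Choose $r$ small, and then $\eta_1$, $\rho$ and $e^{-\kappa q_0}$ small. By Lemma 5.1, the map $Y\mapsto Y-L_q^{-1}\Psi_q(Y)$ is then a $\frac12$-contraction of the ball of radius $r$ about $x^q$, in either norm.

Let $Y_q$ be the limit of its iterates starting from $x^q$. The iterates are polynomials in $(z,W)$ and involve neither $M$ nor $\eta$. For fixed $q$ all our norms are equivalent, because there are finitely many shapes. This proves (5.1), (5.2), holomorphy, and independence of $M$ and $\eta$. For real $z$ and self-adjoint $W$, the iterates are self-adjoint.

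To prove (5.3), put $Y=P_qY_{q+1}$. It lies in the ball of radius $r$ about $x^q$. By (3.3), $\|Y-Y_{q+1}\|_{[2]}\le Ce^{-\kappa q}$. Hence
$$\Psi_q(Y)=\mathcal KP_q\big(DW_z(Y)-DW_z(Y_{q+1})\big)$$
has $[2]$-norm at most $Ce^{-\kappa q}$. The contraction property gives $\|Y-Y_q\|_{[2]}\le C\|\Psi_q(Y)\|_{[2]}$, and (5.3) follows.

Finally, apply $I_N$ to (5.1). The tuple $I_NY_q$ satisfies the equation of Lemma 2.1 with $R=I_N(1-P_q)DW_z(Y_q)$. Proposition 3.2(b) and (3.3) give (5.4). ∎

## 6. Proofs of Theorem A and Corollary B

**Holomorphic approximants.** Fix $W_0\in\mathcal W$ and $\eta=\eta_1$. Let $O$ be an observable of degree $s$. Choose $\Gamma\ge2$ with $\varepsilon\Gamma\ge2(k+2s)$. For $q\ge q_0$, apply Proposition 5.2 with $M=\Gamma q$.

Evaluate $O$ on the tuples $U_{0,u}Y_q(z,W)$, using the product $*_z$ and the map $\operatorname{tr}$ on $\mathcal D$. Let $\varphi_q(z,W)$ be the degree-zero component of the result. On the set $|z|<(\Gamma q)^{-2}$, $\|W-W_0\|<\rho$, both $\varphi_q$ and $\varphi_{q+1}$ are holomorphic. Proposition 3.2(a) and (5.3) give
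$$|\varphi_q|\le C,\qquad|\varphi_{q+1}-\varphi_q|\le Ce^{-\kappa q}. \tag{6.1}$$

Now let $W\in\mathcal W$ lie in this ball, and let $N\ge\Gamma q$ and $z=N^{-2}$. Proposition 3.2(a), applied to $2s$-th powers, gives $\|I_NY_q\|_{2s}\le C$. Replace the letters of $O$ one at a time, and use Hölder's inequality, Lemma 2.2 and (5.4). This gives
$$|\mathbb E_WO-\varphi_q(N^{-2},W)|\le C\|X-I_NY_q\|_2\le Ce^{-\kappa q}. \tag{6.2}$$

**The coefficients.** Set $\varphi_q=0$ for $q<q_0$, and write
$$\varphi_q-\varphi_{q-1}=\sum_{j\ge0}\psi_{q,j}(W)\,z^j.$$
Cauchy's inequality and (6.1) give $|\psi_{q,j}|\le Ce^{-\kappa q}(\Gamma q)^{2j}$. Define
$$O^{(j)}=\sum_q\psi_{q,j}.$$
Since $(\kappa q/2)^{2g}\le(2g)!\,e^{\kappa q/2}$, we have
$$\sum_qe^{-\kappa q}q^{2g}\le C(2/\kappa)^{2g}(2g)!. \tag{6.3}$$
So $O^{(g)}$ is holomorphic on $\|W-W_0\|<\rho$ and satisfies the first bound in (1.3).

**The remainder.** Given $N$, put $Q=\lfloor N/(2\Gamma)\rfloor$. The remainder in (1.3) equals
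$$\big(\mathbb E_WO-\varphi_Q(N^{-2},W)\big)+\sum_{q\le Q}\sum_{j\ge g}\frac{\psi_{q,j}}{N^{2j}}-\sum_{q>Q}\sum_{j<g}\frac{\psi_{q,j}}{N^{2j}}.$$
Put $v_q=2\Gamma q/N$. Then $v_q\le1$ for $q\le Q$ and $v_q>1$ for $q>Q$. Also,
$$|\psi_{q,j}|N^{-2j}\le Ce^{-\kappa q}4^{-j}v_q^{2j}.$$
In both double sums, the inner sum is therefore at most $Ce^{-\kappa q}v_q^{2g}$ in modulus. The first term is at most $Ce^{-\kappa(Q+1)}v_{Q+1}^{2g}$, by (6.2), or by Lemma 2.2 if $Q<q_0$. Summing with (6.3) proves the second bound in (1.3).

**Gluing.** Let $\mathcal U$ be the open $\rho$-neighbourhood of $\mathcal W$ in $\mathcal E$. It does not depend on $O$, on $g$, or on the geometry. Suppose that two $\rho$-balls with centres in $\mathcal W$ meet. Their intersection is convex and contains the midpoint of the centres. It therefore contains a nonempty subset of $\mathcal W$ that is open in the real span of $\mathcal W$. On that subset the two definitions of $O^{(g)}$ agree, by uniqueness of asymptotic expansions. By the identity theorem they agree on the whole intersection. So $O^{(g)}$ is well defined on $\mathcal U$.

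**Identification with maps.** Take $W_0=0$, and consider the potentials $\theta W$ with $W\in\mathcal W$ and small $\theta\ge0$. Induction in (5.1) shows that the coefficients of $\theta^j$ in $Y_q$ and in $\theta DW_z(Y_q)$ have degree at most $1+jk$. If $q\ge\max(q_0,1+jk)$, the middle term of (5.4) is therefore $O(\theta^{j+1})$. By the first inequality in (6.2),
$$\mathbb E_{\theta W}O-\varphi_q(N^{-2},\theta W)=O(\theta^{j+1})\qquad(N\ge\Gamma q).$$

For fixed $N$, the function $\theta\mapsto\mathbb E_{\theta W}O$ is smooth on $[0,1]$, because convexity gives a uniform Gaussian bound on the densities. Its $j$-th Taylor coefficient at $0$ is the polynomial in $N^{-2}$ given by Wick's formula. The coefficient of $\theta^j$ in $\varphi_q(z,\theta W)$ agrees with this polynomial at $z=N^{-2}$ for all large $N$, hence identically. Letting $q\to\infty$ identifies the Taylor series of $O^{(g)}$ along every direction in $\mathcal W$, and therefore on $\mathcal E$.

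**Free energy and cumulants.** Translation invariance gives
$$F_N(W)=-\int_0^1\mathbb E_{\theta W}\operatorname{tr}W(X_0)\,d\theta.$$
Expand $\operatorname{tr}W$ into monomials and integrate (1.3). This proves the assertions for $F_N$, since $\mathcal U$ is convex and contains $0$.

A joint cumulant of $r$ normalized traces is a polynomial in expectations of observables. The bounds by $C$ and $Ce^{-\kappa q}$ in (6.1) and (6.2) are stable under sums and products, so the cumulant satisfies (1.3). In its Wick expansion, a connected map of genus $g$ has weight $N^{2-2r-2g}$. The first $r-1$ coefficients therefore vanish near $0$, and hence on $\mathcal U$. Shifting the index by $r-1$ only changes $C$. This completes the proof of Theorem A. ∎

**Remark 6.1 (optimality).** Take $m=1$ and $W=tX^4$. Suppose that $|F^{(g)}|\le C^{g+1}((2g)!)^\alpha$ on a fixed disc about $0$, for some $0<\alpha<1$. A connected map with $j$ quartic vertices has $2g\le j+1$. By Cauchy's inequality, the $j$-th coefficient of the formal free energy at $N=1$ would be at most $C^j(j!)^\alpha$ in modulus. The same type of bound would hold for its exponential. But the $j$-th coefficient of the exponential has modulus $(4j-1)!!/j!\ge j!$, a contradiction.

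**Proof of Corollary B.** Suppose that a sequence of quantities satisfies (1.3) with a common $C$ and $\mathcal U$, and converges for each $N$ and each $W\in\mathcal W$. By Montel's theorem and a diagonal argument, all coefficients converge along a subsequence. The limit then satisfies (1.3). This proves the assertion about infinite-volume limits.

For the Hamiltonian, fix $\beta\ge1$. Take $\Lambda=\mathbb Z/L\mathbb Z$, $h=\beta/L$, and
$$(\Delta X)_u=h^{-2}(X_{u+1}+X_{u-1}-2X_u).$$
This is a geometry, because
$$h^{-1}(1-\Delta)^{-1}(0,0)=\frac1\beta\sum_{j\bmod L}\frac1{1+4h^{-2}\sin^2(\pi j/L)}\le\frac1\beta\sum_{j\in\mathbb Z}\frac1{1+16j^2/\beta^2}\le\frac1\beta+\frac\pi4<2.$$
Let $\mathsf H_W$ denote the Hamiltonian. For fixed $N$, the Feynman–Kac formula for the trace [Si] gives
$$\lim_{L\to\infty}F_N(W)=\frac1{N^2\beta}\log\frac{\operatorname{Tr}e^{-\beta\mathsf H_W}}{\operatorname{Tr}e^{-\beta\mathsf H_0}}.$$
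Indeed, the lattice integral replaces the integral of the potential along a Brownian loop by a Riemann sum. By convexity, that sum is at least $\beta$ times the potential at the mean of the sampled points. Using this mean as the integration variable justifies dominated convergence.

As $\beta\to\infty$, the right side tends to $m/2-N^{-2}E_N(W)$. Apply the first paragraph to these two limits in turn. ∎

## 7. Proof of Theorem C

We use the following theorem of Haagerup and Thorbjørnsen [HT], together with the almost sure form of Voiculescu's asymptotic freeness. For independent GUE matrices, the normalized trace and the operator norm of every polynomial converge almost surely to those of the same polynomial in a free semicircular family.

Take $W_0=W$, and let $x_u=U_{0,u}x$ act on $\mathcal F$ by left multiplication. A real vector $\xi\in H$ acts as the sum of its creation and annihilation operators. Real orthonormal vectors therefore form a free semicircular family, with trace $\tau(f)=f_0$. Moreover,
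$$\|f\|_{\rm op}\le\sum_n(n+1)\|f_n\|\le C\|f\|_*.$$
By induction on the degree, every elementary tensor is a polynomial in vectors of degree one.

Fix $\delta>0$. Since $\|x\|_*<\infty$, there are real orthonormal vectors $\xi_1,\dots,\xi_r$ and polynomials $Q_{u,i}$ such that, for the basic product,
$$\|x_{u,i}-Q_{u,i}(\xi)\|_*\le\delta\qquad\text{for all }u,i.$$
In particular, the $x_{u,i}$ lie in the semicircular $C^*$-algebra.

Apply Proposition 5.2 with $M=N$, $z=N^{-2}$ and $q=\lceil\log^2N\rceil$. Let $R$ be the difference between the $i$-th component of $U_{0,u}Y_q$ and $Q_{u,i}(\xi)$ evaluated with $*_z$. Fix $\eta$ small enough, depending on $\delta$ and the $Q_{u,i}$. By (5.2) and Proposition 3.2(a), we have $\|R\|_{[3]}\le2\delta$ for large $N$.

Since $2q^2\le\varepsilon N$ for large $N$, Proposition 3.2(a) also gives
$$\mathbb E\|I_NR\|_{\rm op}^{2q}\le N\,\mathbb E\operatorname{tr}\big((I_NR)^*I_NR\big)^q\le N(C\delta)^{2q},$$
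with $C$ independent of $\delta$ and $\eta$. Hence $\mathbb P(\|I_NR\|_{\rm op}>eC\delta)\le Ne^{-2q}$, which is summable in $N$. By (5.4),
$$\mathbb E\|X-I_NY_q\|_{\rm op}^2\le CNe^{-2\kappa q},$$
which is also summable. Almost surely, therefore,
$$\limsup_{N\to\infty}\big\|X_{u,i}-Q_{u,i}(G(\xi_1),\dots,G(\xi_r))\big\|_{\rm op}\le C\delta.$$

The matrices $G(\xi_j)$ are independent GUE matrices. Apply the quoted theorem to $P(Q(G(\xi)))$, and let $\delta\to0$ along a sequence. This proves both limits in Theorem C. We may take the noises for different $N$ independent, so by the Borel–Cantelli lemmas the conclusion holds for any coupling of the models. ∎
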